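\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{prob}[thm]{Problem}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\osc}{osc}
\newcommand{\frakK}{\mathfrak{K}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title{Quasi-isometric Rigidity and Regular Square Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

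\begin{abstract}
Let $L$ be an odd graph, such as the Petersen graph, and let $X$ be the CAT(0) square complex whose links are all isomorphic to $L$.
We prove that each quasi-isometry of $X$ is at bounded distance from an automorphism.
Hence every group quasi-isometric to the right angled Coxeter group $W_L$ is commensurable with it.
This settles the one-ended hyperbolic case of a problem of Woodhouse.
The main step, that the quasi-isometry group is uniform, applies to a much larger family of regular square complexes.
\end{abstract}

\maketitle

A finitely generated group is \emph{quasi-isometrically rigid} if it is abstractly commensurable with every finitely generated group quasi-isometric to it.
For a group acting geometrically on a complex $X$, a proof of rigidity usually has two halves.
One shows that the quasi-isometries of $X$ are close to automorphisms.
The other shows that the uniform lattices in $\Aut(X)$ are commensurable, in the manner of Leighton's theorem for trees~\cite{Leighton82}.
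For the right angled Fuchsian buildings the first half is due to Bourdon and Pajot~\cite{BourdonPajot00}, and the second to Haglund~\cite{Haglund06} together with Agol~\cite{Agol13}.

Woodhouse~\cite{Woodhouse23} proved the second half for a family of Lazarovich's regular cube complexes~\cite{Lazarovich18}.
Given a finite set $\Delta$, write $\frakK_n(\Delta)$ for the \emph{Kneser complex}, whose simplices are the families of pairwise disjoint $n$-element subsets of $\Delta$.
Take $L=\frakK_n(\Delta)$ with $n\geq 2$ and $|\Delta|=nd+1$, and let $D(L)$ be the Davis complex of the right angled Coxeter group $W_L$.
This complex is a tree for $d=1$ and contains flats for $d\geq 3$.
For $d=2$ the link $L$ is an \emph{odd graph}, the smallest being the Petersen graph, and $D(L)$ is a one-ended hyperbolic square complex.
In that case Woodhouse showed that any two compact complexes covered by $D(L)$ have a common finite cover.
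He asked whether the quasi-isometries of $D(L)$ are close to automorphisms, and pointed out that in the hyperbolic case this would make $W_L$ rigid.
Our main result is that they are.

\begin{thm}\label{thm:main}
Let $n\geq 2$, let $|\Delta|=2n+1$, and let $L=\frakK_n(\Delta)$.
Every quasi-isometry of $D(L)$ is at finite distance from a unique automorphism.
\end{thm}

Woodhouse also asked whether the non-hyperbolic complexes in his family admit uniform lattices that are not virtually special.
Proposition~\ref{prop:exotic} shows that they do, so we can say exactly which of the groups are rigid.

\begin{cor}\label{cor:rigid}
Let $n\geq 2$, $d\geq 1$, $|\Delta|=nd+1$ and $L=\frakK_n(\Delta)$.
Then $W_L$ is quasi-isometrically rigid if and only if $d\leq 2$.
\end{cor}

\begin{proof}
For $d=1$ this is the classical rigidity of virtually free groups.
For $d\geq 3$, Proposition~\ref{prop:exotic} gives a group that is quasi-isometric to $W_L$ and, unlike $W_L$, is not residually finite.

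Let $d=2$ and let $\Gamma$ be quasi-isometric to $W_L$.
Then $\Gamma$ quasi-acts properly and coboundedly on $D(L)$.
The distance in Theorem~\ref{thm:main} is bounded in terms of the quasi-isometry constants (see (B2) below), so the theorem converts this quasi-action into a proper cocompact action by automorphisms.
By~\cite[Theorem 1.1]{Agol13} the hyperbolic group $\Gamma$ is virtually special, so it has a torsion-free subgroup of finite index, as does $W_L$.
The quotients of $D(L)$ by these two subgroups have a common finite cover by~\cite{Woodhouse23} (see also~\cite{Shepherd24}).
\end{proof}

Most of the proof of Theorem~\ref{thm:main} uses only the local symmetry of $L$.
It applies whenever $L$ is \emph{admissible} in the sense of Definition~\ref{defn:admissible}.
This covers all connected regular graphs of valence at least $3$ and girth at least $5$ that are superstar-transitive in Lazarovich's sense, and all connected cubic $3$-arc-transitive graphs of girth at least $5$.

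\begin{thm}\label{thm:uniform}
For each admissible graph $L$ there is a constant $K$ such that every quasi-isometry of $D(L)$ is at finite distance from a $(K,K)$-quasi-isometry.
\end{thm}

\subsection{Strategy}
The hyperplanes cut the boundary $Z$ of $D(L)$ into smaller and smaller \emph{cells}, each attached to its neighbours along a bounded number of Cantor sets, its \emph{terminals}.
Compact groups of automorphisms are transitive on the terminals, so for the purposes of analysis a terminal behaves like a point.
In Section~\ref{sec:energy} we use this to find an exponent $p>1$ and a scale invariant $p$-energy $E$ for functions on $Z$.
A quasi-isometry changes $E$ by at most a factor depending on its constants.

The central point, in Section~\ref{sec:distortion}, is that this factor has a universal bound, for a topological reason.
Suppose that a function is constant on each terminal.
Then every cell whose terminal values are not all equal yields an essential map from $Z$ to the circle.
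Essential maps have a definite amount of energy, and they stay essential under any homeomorphism.
So no homeomorphism can decrease the energy of such a function by more than a fixed factor.
Because $p>1$ these functions are dense, and Theorem~\ref{thm:uniform} follows.

In Section~\ref{sec:walls} we deduce that the boundary of a hyperplane has an open stabilizer in the quasi-isometry group.
Its image under a quasi-isometry is therefore invariant under many automorphisms.
For the odd graphs, this forces the image to be the boundary of a hyperplane.

\subsection{Previous results and sources of the methods}
The closest precedents are the theorem of Bourdon and Pajot~\cite{BourdonPajot00} and its extension to Fuchsian buildings by Xie~\cite{Xie06}, which continue Pansu's work on rank one symmetric spaces~\cite{Pansu89}.
Bounds and Xie~\cite{BoundsXie20} and Shepherd~\cite{Shepherd24} applied Xie's theorem to $W_L$ when $L$ is a thick generalized polygon.
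These results rest on an explicit Loewner metric on the boundary, which comes from the apartments of the building.
Odd graphs are not generalized polygons, and we neither construct nor use such a metric.
Other rigidity theorems for hyperbolic groups exploit special topological features of the boundary~\cite{KapovichKleiner00,BKM09,ShepherdWoodhouse22}.

Several of our tools are adapted from elsewhere.
Automorphisms supported on a half-space were studied by Haglund and Paulin~\cite{HaglundPaulin98}, and our subdivision follows the normal cube paths of Niblo and Reeves~\cite{NibloReeves98}.
Combinatorial modulus on the boundaries of Coxeter groups was developed by Bourdon and Kleiner~\cite{BourdonKleiner13}.
The construction of $E$ is modelled on that of $p$-energies on fractals~\cite{CaoGuQiu22,Kigami23}.
The energy gap for essential maps is familiar on manifolds~\cite{White86}, and the passage from capacities to equicontinuity goes back to Ferrand~\cite{Ferrand96}.
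We prove everything that we need from these theories.

We do not treat Woodhouse's question on quasi-isometries for $d\geq 3$, and we leave the following open.

\begin{prob}
Does the conclusion of Theorem~\ref{thm:main} hold for every admissible graph?
\end{prob}

\section{Preliminaries}

\subsection{Admissible Graphs}
For a vertex $v$ of a finite graph $L$, let $\lk(v)$ be its set of neighbours and let $\st(v)=\lk(v)\cup\{v\}$.
Let $F_v\leqslant\Aut(L)$ be the pointwise stabilizer of $\st(v)$.

\begin{defn}\label{defn:admissible}
A finite graph $L$ is \emph{admissible} if
\begin{enumerate}
\item it is connected and vertex-transitive, with valence $q+1\geq 3$ and girth at least $5$;
\item for all adjacent $v,w$, the group $F_v$ induces every permutation of $\lk(w)-\{v\}$.
\end{enumerate}
\end{defn}

The stabilizer of a vertex then induces every permutation of its neighbours.

\begin{exmp}
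The odd graph $\frakK_n(\Delta)$, with $|\Delta|=2n+1$ and $n\geq2$, is admissible with $q=n$.
Indeed, the group $\Sym(v)$ of permutations supported on the subset $v$ lies in $F_v$.
If $w$ is adjacent to $v$, its other neighbours are the sets $\Delta-w-\{j\}$ with $j\in v$, and $\Sym(v)$ permutes these arbitrarily.
\end{exmp}

\begin{lem}\label{lem:graph}
An admissible graph $L$ is $3$-connected, and $L-\st(v)$ is connected for every $v$.
\end{lem}

\begin{proof}
A connected vertex-transitive graph of valence $k$ has connectivity at least $2(k+1)/3$ by~\cite[Theorem 3.4.2]{GodsilRoyle}, which gives the first claim.

For $w\in\lk(v)$, the components of $L-\st(v)$ induce an $F_v$-invariant partition of $\lk(w)-\{v\}$.
It has one part or consists of singletons, and the same alternative holds for all adjacent pairs $(v,w)$.
If it has one part, then $L-\st(v)$ is connected because $L-v$ is.

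Suppose that it consists of singletons.
By $3$-connectivity a component $D$ of $L-\st(v)$ is adjacent to three vertices $w,w',w''\in\lk(v)$.
They have unique neighbours $a,a',a''$ in $D$, which are distinct by the girth assumption.
A path from $a'$ to $a''$ in $D-a$ would join $w'$ to $w''$ in $L-\st(w)$, contrary to our supposition.
So $a$ separates $a'$ from $a''$ in $D$.
Likewise $a'$ separates $a$ from $a''$, which is absurd.
\end{proof}

\subsection{Right Angled Coxeter Groups}
Until Section~\ref{sec:exotic}, $L$ is admissible, $W=W_L$ and $X=D(L)$.
General references are~\cite{Davis08,BridsonHaefliger99,Sageev14}.
The group $W$ is generated by one involution for each vertex of $L$, with adjacent generators commuting.
The CAT(0) square complex $X$ has vertex set $W$, and an edge labelled $v$ from $x$ to $xv$.
The group $\Aut(L)$ acts on $W$, and hence on $X$ fixing the vertex $1$.

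Let $H(x,v)$ be the hyperplane dual to the edge from $x$ to $xv$.
It is a $(q+1)$-regular tree, parallel to the convex subcomplex on $xW_{\lk(v)}$.
Let $\h(x,v)$ be the closed half-space that it bounds and that does not contain $x$.
If $w\in\lk(v)$, then $H(x,v)$ crosses $H(x,w)$ and $\h(xv,w)=\h(x,w)$.
If $a\notin\st(v)$, then $\h(x,a)$ is disjoint from $\h(x,v)$ and $\h(xv,a)\subsetneq\h(x,v)$.
Every half-space that misses $x$ lies in some $\h(x,v)$.

The complex $X$ is hyperbolic~\cite{Moussong88}.
Give $Z=\partial X$ a visual metric.
We use the following standard facts.
\begin{itemize}
\item[(B1)] For closed convex sets with a common point, the boundary of the intersection is the intersection of the boundaries. The diameter of $\partial\h$ tends to $0$ as the distance from $1$ to the half-space $\h$ tends to infinity.
\item[(B2)] A quasi-isometry of $X$ induces a homeomorphism of $Z$. If this is the identity, then the quasi-isometry moves points by a distance bounded in terms of its constants.
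\item[(B3)] $W$ acts properly and cocompactly on the triples of distinct points of $Z$. Its infinite order elements have north--south dynamics, and their pairs of fixed points are dense in $Z\times Z$. The same density holds for $W_{\lk(v)}$ in $\partial H(1,v)$.
\end{itemize}
We write $G\leqslant\Homeo(Z)$ for the group of homeomorphisms induced by quasi-isometries, with the topology of uniform convergence.

A \emph{wall} is the boundary of a hyperplane.
The \emph{closed sides} of $\partial H(x,v)$ are $Z^+(x,v)=\partial\h(x,v)$ and $Z^-(x,v)=Z^+(xv,v)$.
They cover $Z$ and meet in the wall.
Their complements are the \emph{open sides}, and we put $Z^\circ(x,v)=Z-Z^-(x,v)$.

\subsection{Legs}
For adjacent $v$ and $w$, the boundary of the half-tree $H(x,v)\cap\h(x,w)$ is the \emph{leg}
\[
t(x,v,w)=\partial H(x,v)\cap Z^+(x,w).
\]
It is the disjoint union of its $q$ \emph{sublegs} $t(xw,v,a)=t(xwv,v,a)$, where $a\in\lk(v)-\{w\}$.
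Each leg carries the probability measure that divides mass equally among sublegs at every stage.

For a half-space $\h$, let $A_\h$ be the compact group of automorphisms of $X$ that fix the opposite half-space pointwise.
If $\pi\in F_w$, then $x\pi x^{-1}$ fixes the carrier of $H(x,w)$ pointwise.
We can apply it on each side separately, so
\begin{equation}\label{eq:half}
xF_wx^{-1}\subseteq A_{\h(x,w)}\,A_{\h(xw,w)}.
\end{equation}

\begin{lem}\label{lem:transitive}
The group $A_{\h(x,w)}$ is transitive on the leg $t(x,v,w)$.
\end{lem}

\begin{proof}
By~\eqref{eq:half} and admissibility it is transitive on the sublegs.
It contains the corresponding groups $A_{\h(xw,a)}$ of the sublegs.
Now use induction and compactness.
\end{proof}

\section{Subdividing the Boundary}\label{sec:cells}

\subsection{Cells and terminals}
Let $x\in W$ and let $\sigma$ be a vertex or an edge of $L$, regarded as a set of vertices.
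The \emph{cell} of type $\sigma$ \emph{based} at $x$ is
\[
c(x,\sigma)=\bigcap_{v\in\sigma}Z^+(x,v)\cap\bigcap_{v\notin\sigma}Z^-(x,v).
\]
It is the boundary of the corresponding intersection $X(x,\sigma)$ of half-spaces.
The \emph{terminals} of the \emph{vertex cell} $c(x,\{w\})$ are the $q+1$ legs $t(x,v,w)$ with $v\in\lk(w)$.
The terminals of the \emph{edge cell} $c(x,\{v,w\})$ are $t(x,v,w)$ and $t(x,w,v)$.

\begin{lem}\label{lem:cells}
The cells based at $x$ cover $Z$, and their terminals are pairwise disjoint.
A point of $t(x,v,w)$ lies in $c(x,\{w\})$ and $c(x,\{v,w\})$, and in no other of these cells.
A point in no terminal lies in exactly one of them.
\end{lem}

\begin{proof}
Distinct vertices $v,a$ have at most one common neighbour, so $W_{\lk(v)}\cap W_{\lk(a)}$ is finite.
By (B1) the walls $\partial H(x,v)$ and $\partial H(x,a)$ are disjoint.
If $v$ and $a$ are not adjacent, then $Z^+(x,v)\cap Z^+(x,a)$ lies in both walls, so it is empty.
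Also $\bigcap_vZ^-(x,v)$ is empty, being the boundary of a bounded set.

Given $z\in Z$, choose for each $v$ a side $Z^\pm(x,v)$ containing $z$.
By the above, the vertices given the sign $+$ form a vertex or an edge of $L$.
The choice is unique unless $z$ lies on one of the walls, and then there are two choices, differing at one vertex.
\end{proof}

So the cells based at $x$ are glued in the pattern of the barycentric subdivision of $L$.
Let $M$ be their number.

Put $\sigma^*=\st(v)$ if $\sigma=\{v\}$, and $\sigma^*=\sigma$ if $\sigma$ is an edge.
Let $y=x\sigma$ be the product of $x$ with the generators in $\sigma$.
The \emph{children} of $c(x,\sigma)$ are the cells $c(y,\tau)$, where $\tau$ is a vertex or an edge of $L-\sigma^*$.
These definitions are equivariant under $\Aut(X)$.

\begin{lem}\label{lem:children}
Let $c$ be a cell.
\begin{enumerate}
\item\label{it:union} The cell $c$ is the union of its children. Each subleg of a terminal of $c$ is a terminal of exactly one child, which is a vertex cell. Each remaining terminal of a child is shared by one vertex child and one edge child.
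\item\label{it:two} No child meets two terminals of $c$.
\item\label{it:conn} Any two children are joined by a sequence of children in which consecutive ones share a terminal.
\item\label{it:chains} Any two terminals $t,t'$ of $c$ are joined by two chains with no child in common.
\end{enumerate}
Here a \emph{chain} is a sequence of distinct children, the first meeting $t$ and the last meeting $t'$, in which consecutive ones share a terminal or meet a common terminal of $c$.
\end{lem}

\begin{proof}
Let $c=c(x,\sigma)$.
A vertex $a\notin\sigma^*$ lies outside the star of some $v\in\sigma$, so its half-space is redundant in the definition of $X(x,\sigma)$.
Hence $X(x,\sigma)$ is the intersection, over $a\in\sigma^*$, of the half-spaces of $H(y,a)$ that contain $y$.
In particular it contains $X(y,\tau)$ for each child.
Lemma~\ref{lem:cells} at the vertex $y$ now gives~(\ref{it:union}).

The terminals of $c$ correspond to the vertices of $\lk(v)$ if $\sigma=\{v\}$, and to $v$ and $w$ if $\sigma=\{v,w\}$.
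The child $c(y,\{a\})$ meets the terminals corresponding to neighbours of $a$.
So~(\ref{it:two}) holds because the girth is at least $5$, and~(\ref{it:conn}) holds because $L-\sigma^*$ is connected.
For~(\ref{it:chains}), take two internally disjoint paths in $L$ minus the vertex $v$, or in $L$ minus the open edge $vw$.
They exist by $3$-connectivity.
\end{proof}

\subsection{Levels}
Taking children $k$ times produces the \emph{descendants of depth $k$} of a cell.
The cells of \emph{level $m$} are the descendants of depth $m$ of the cells based at $1$.
By induction the terminals of level $m$ are pairwise disjoint, each is shared by exactly two cells of level $m$, and every other point lies in exactly one such cell.

Let $c(x,\sigma)$ have level $m$ and let $v\in\sigma$.
Then $\h(x,v)$ ends a strictly decreasing sequence of $m+1$ half-spaces that miss $1$.
So the diameter of $Z^+(x,v)$, and hence that of the cell, tends to $0$ uniformly as $m\to\infty$.

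\begin{lem}\label{lem:topology}
\leavevmode
\begin{enumerate}
\item\label{it:peano} The space $Z$ is path connected and locally path connected. Cells and closed sides are path connected, as is the union of all but one of the cells based at a vertex.
\item\label{it:sides} Open sides are connected, and the frontier of an open side is its wall. Moreover
\begin{equation}\label{eq:side}
Z-Z^+(x,v)=\bigcup_{y\in xW_{\lk(v)}}\ \bigcup_{a\notin\st(v)}Z^+(y,a).
\end{equation}
\item\label{it:small} Each point of $Z$ lies in open sides of arbitrarily small diameter.
\item\label{it:order} Half-spaces satisfy $\h\subseteq\h'$ if and only if $\partial\h\subseteq\partial\h'$.
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{it:peano}) By Lemma~\ref{lem:children}(\ref{it:conn}), the descendants of any given depth of a cell have a connected intersection graph.
Their diameters tend to $0$, so the compact cell is connected.
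The descendants containing a given point then provide small connected neighbourhoods of it.
Thus cells, and likewise $Z$, are locally connected continua, so they are path connected and locally path connected.
The other sets named are unions of cells in a connected pattern.

Since walls are totally disconnected, it also follows that each cell has points outside its terminals.

(\ref{it:sides}) The right side of~\eqref{eq:side} lies in the left side by the proof of Lemma~\ref{lem:cells}.
Conversely, let $z\notin Z^+(x,v)$.
Follow a sequence of cells containing $z$, each a child of the previous one, starting from a cell based at $x$.
As long as the types are vertices of $\lk(v)$, the cells meet $\partial H(x,v)$ and the next base vertex lies in $xW_{\lk(v)}$.
This cannot continue forever, because $z\notin\partial H(x,v)$.
The first other type does not contain $v$, so it contains some $a\notin\st(v)$.
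This proves~\eqref{eq:side}.

For fixed $y$ the inner union is connected by Lemma~\ref{lem:graph}.
For $w\in\lk(v)$, the unions for $y$ and $yw$ share the sets $Z^+(y,a)$ with $a\in\lk(w)-\{v\}$.
So the open side is connected.
A point of the wall lies in arbitrarily small cells within either closed side, so it is a limit of points of either open side.

(\ref{it:small}) By Lemma~\ref{lem:cells}, each point of $c(x,\sigma)$ lies in $Z^\circ(x,v)$ for some $v\in\sigma$.

(\ref{it:order}) Suppose that $\h\not\subseteq\h'$, and take a vertex $x\in\h-\h'$.
The half-space opposite to $\h$ lies in some $\h(x,v)$, and $\h'$ lies in some $\h(x,v')$.
For $a\neq v,v'$, a point of $c(x,\{a\})$ outside its terminals belongs to $\partial\h-\partial\h'$.
\end{proof}

\begin{lem}\label{lem:cover}
For each $f\in G$ there is a constant $K_f$ with the following property.
For all $m$, the image $f(c)$ of each cell $c$ of level $m$ can be covered by at most $K_f$ cells of level at most $K_f(m+1)$, in such a way that no cell is used more than $K_f$ times altogether.
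\end{lem}

\begin{proof}
The vertex $x\sigma$ lies on a combinatorial geodesic from $x$ to any vertex of $X(x,\sigma)$.
By induction, the base vertex $x$ of a cell $c$ of level $m$ lies on a geodesic ray from $1$ to any given point of $c$.
The word length of the base vertex grows by $1$ or $2$ from each level to the next, so $m\leq|x|\leq 2m$.
Also $x$ lies in the region $X(x',\sigma')$ of each ancestor of $c$, so it determines the ancestors.
Hence at most $M$ cells, over all levels, are based at $x$.

Let $\tilde f$ be a quasi-isometry inducing $f$, and let $z\in c$.
By the Morse lemma, all geodesic rays from $1$ to $f(z)$ pass uniformly close to $\tilde f(x)$.
So a nested sequence of cells containing $f(z)$ includes one based within a distance $R=R(\tilde f)$ of $\tilde f(x)$.
Cover $f(c)$ by all the cells, of any level, that are based in this $R$-ball.
The bounds follow because $X$ has bounded valence and $\tilde f$ is a quasi-isometry.
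\end{proof}

\section{Constructing the Energy}\label{sec:energy}

\subsection{Conventions}
Let $p\geq 1$.
We write $\lesssim$ and $\asymp$ for inequalities up to constants that depend only on $L$ and on an upper bound for $p$.

If $u$ is a continuous real function on a leg $t$, then $u(t)$ denotes its mean.
For a cell $c$, let $r(c,u)$ be the largest difference between two of its terminal means.
Put
\[
e(c,u)=\Big(\sum_{\{t,t'\}}|u(t)-u(t')|^p\Big)^{1/p},\qquad E_k(u,c)=\sum_{c'}e(c',u)^p.
\]
The first sum is over pairs of terminals of $c$, and the second is over descendants of depth $k$.
Note that $r\leq e\lesssim r$.

\subsection{The critical exponent}
A \emph{$k$-potential} on $c$ is a function on the union of the terminals of the depth $k$ descendants that is constant on each terminal of each descendant of depth $0,1,\dots,k$.
Given \emph{data} $b$, meaning a value for each terminal of $c$, let $\mu_k(c,b)$ be the minimum of $E_k(u,c)$ over the $k$-potentials extending $b$.

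The function $\mu_k(c,\cdot)^{1/p}$ is a seminorm that vanishes on constants.
It does not increase when $b$ is composed with a $1$-Lipschitz function.
Minimizing inside each descendant of depth $j$ gives
\begin{equation}\label{eq:dp}
\mu_{j+k}(c,b)=\min_u\sum_{c'\text{ of depth }j}\mu_k(c',u),
\end{equation}
where $u$ ranges over the $j$-potentials extending $b$.

\begin{prop}\label{prop:critical}
There is $p>1$ such that $\mu_k(c,b)\asymp e(c,b)^p$ for all $k$, $c$ and $b$.
\end{prop}

\begin{proof}
Let $1_t$ be the data equal to $1$ on the terminal $t$ and $0$ on the others.
Write $\alpha_k=\mu_k(c,1_t)$ for an edge cell and $\beta_k=\mu_k(c,1_t)$ for a vertex cell.
By symmetry these do not depend on $c$ or $t$.

For an edge cell, $\mu_k(c,b)=\alpha_ke(c,b)^p$.
We claim that for a vertex cell, $\mu_k(c,b)\asymp\beta_ke(c,b)^p$.
The upper bound follows by expanding $b-\min b$ in the $1_t$.
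For the lower bound, let $t,t'$ carry the largest and smallest values.
Some automorphism $\pi$ preserving $c$ transposes $t$ and $t'$ and preserves the other terminals.
The positive part of $b-b\circ\pi$ is $r(c,b)1_t$, so $r(c,b)^p\beta_k\leq2^p\mu_k(c,b)$.

Put $\gamma_k=\min(\alpha_k,\beta_k)$, and apply~\eqref{eq:dp} with $j=1$ and $b=1_t$.
Some child $c'$ in a chain from $t$ to another terminal has $r(c',u)\geq 1/M$.
So $\mu_{k+1}(c,1_t)\gtrsim\gamma_k$.
For the reverse inequality we use two $1$-potentials.
The extension of $1_t$ by zero has $r=0$ on every edge child, so $\mu_{k+1}(c,1_t)\lesssim\beta_k$.
The function equal to $1$ on all terminals of the children meeting $t$, and $0$ elsewhere, extends $1_t$ by Lemma~\ref{lem:children}(\ref{it:two}).
It has $r=0$ on every vertex child, so $\mu_{k+1}(c,1_t)\lesssim\alpha_k$.

Therefore $\alpha_{k+1}\asymp\gamma_k\asymp\beta_{k+1}$, and
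\[
\mu_k(c,b)\asymp\gamma_k\,e(c,b)^p\quad\text{for all }k,c,b.
\]
Now~\eqref{eq:dp} gives $\gamma_{j+k}\asymp\gamma_j\gamma_k$.
By Fekete's lemma there is $\lambda(p)>0$ with $\gamma_k\asymp\lambda(p)^k$.
Each $\gamma_k$ is continuous in $p$ and the constants are locally uniform, so $\lambda$ is continuous.

For any potential, Lemma~\ref{lem:children}(\ref{it:chains}) shows that the sum of $r$ over the children of a cell is at least twice its value on the cell.
Hence $\lambda(1)\geq2$.
On the other hand, given data on a cell, assign the midpoint of their range to each terminal shared by two children.
By Lemma~\ref{lem:children}(\ref{it:two}), the value of $r$ on each child is at most half its value on the cell.
Repeating this gives $\lambda(p)\leq M2^{-p}$.
So $\lambda(p)=1$ for some $p>1$.
\end{proof}

\textbf{We fix this $p$ from now on}, so the implied constants depend only on $L$.

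\begin{lem}\label{lem:poincare}
Let $u$ be continuous on a cell $c$.
Then $e(c,u)^p\lesssim E_k(u,c)$ for all $k\geq0$.
If $k\geq1$, then any two means of $u$ over terminals of $c$ or of its children differ by $\lesssim E_k(u,c)^{1/p}$.
\end{lem}

\begin{proof}
Let $c$ be based at $x$, and let $\bar u$ be the average of $u$ over the compact group of automorphisms fixing $x$ and its neighbours.
This group preserves each terminal of $c$, so $u$ and $\bar u$ have the same means on them.
It permutes the descendants of depth $k$, so $E_k(\bar u,c)\leq E_k(u,c)$ by convexity.
It contains $A_{\h(y,a)}$ whenever $c(y,\tau)$ is a descendant and $a\in\tau$.
By Lemma~\ref{lem:transitive}, $\bar u$ is therefore constant on each terminal of each descendant.
So it restricts to a $k$-potential, and Proposition~\ref{prop:critical} gives the first claim.

For the second, apply the first to the children and use Lemma~\ref{lem:children}(\ref{it:conn}).
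The mean over a terminal of $c$ is the average of the means over its sublegs.
\end{proof}

Write $\osc_c(u)$ for the diameter of $u(c)$.

\begin{lem}\label{lem:extension}
Any data $b$ on a cell $c$ extend to a continuous function $h:c\to[\min b,\max b]$ that is constant on each terminal of each descendant, and satisfies
\[
\sum_{c'\text{ of depth }j}\osc_{c'}(h)^p\lesssim e(c,b)^p\quad\text{for all }j.
\]
\end{lem}

\begin{proof}
Let $u_k$ be a minimizing $k$-potential extending $b$.
For a descendant $c'$ of depth $j\leq k$, let $I(c')$ be the interval spanned by its terminal values.
Truncation does not increase $E_k$.
By truncating in order of increasing depth, we may assume that the values of $u_k$ inside each $c'$ lie in $I(c')$.

Put $\mathcal E(c')=E_{k-j}(u_k,c')$, which is additive over children.
By minimality and Proposition~\ref{prop:critical}, $\mathcal E(c')\asymp|I(c')|^p$.
Let $j<k$ and let $c''$ be a child of $c'$.
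The terminals of $c'$ with extreme values are joined by a chain avoiding $c''$, so another child has an interval of length at least $|I(c')|/M$.
Hence $\mathcal E(c'')\leq\vartheta\,\mathcal E(c')$, with $\vartheta<1$ depending only on $L$.
At depth $j$ we obtain
\[
\max_{c'}|I(c')|^p\lesssim\vartheta^je(c,b)^p,\qquad\sum_{c'}|I(c')|^p\lesssim e(c,b)^p.
\]

Pass to a subsequence of the $u_k$ that converges on every terminal.
The limiting intervals are nested and obey the same bounds.
Descendants of equal depth that meet have intervals that meet.
So there is a continuous $h$ with $h(c')\subseteq I(c')$ for all $c'$.
The limiting value on a terminal lies in the interval of each deeper descendant meeting that terminal, so $h$ takes this value there.
\end{proof}

\subsection{The function space}
For $u\in C(Z)$, summing over the cells $c$ of level $m$, define
\[
E_m(u)=\sum_ce(c,u)^p,\qquad O_m(u)=\sum_c\osc_c(u)^p.
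\]
The \emph{energy} of $u$ is $E(u)=\sup_mE_m(u)$, and $\cF$ is the space of continuous functions of finite energy.
The function $E^{1/p}$ is a seminorm on $\cF$, and $E$ is lower semicontinuous under uniform convergence.
Lemma~\ref{lem:poincare} gives $E_j\lesssim E_m$ for $j\leq m$, so
\begin{equation}\label{eq:monotone}
E(u)\lesssim\liminf_mE_m(u)\lesssim\liminf_mO_m(u).
\end{equation}

Let $h_ju$ be obtained by applying Lemma~\ref{lem:extension} to the terminal means of $u$ on each cell of level $j$.
Then $h_ju$ is continuous, and it has the same means as $u$ on all terminals of level at most $j$.
It converges uniformly to $u$ as $j\to\infty$, and
\begin{equation}\label{eq:interpolate}
O_m(h_ju)\lesssim E(u)\quad\text{for all }m\geq j.
\end{equation}

\begin{lem}\label{lem:bounded}
For each $f\in G$ there is $C_f$ such that $E(u\circ f)\leq C_fE(u)$ for all $u\in\cF$.
\end{lem}

\begin{proof}
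Let $\phi=h_ju$.
As $f(c)$ is connected, the oscillation of $\phi$ on it is at most the sum of its oscillations on the cells of any cover.
So Lemma~\ref{lem:cover} gives
\[
\sum_{m\leq N}O_m(\phi\circ f)\leq K_f^{\,p}\sum_{m\leq K_f(N+1)}O_m(\phi).
\]
Divide by $N$ and let $N\to\infty$.
By~\eqref{eq:monotone} and~\eqref{eq:interpolate} we get $E(\phi\circ f)\lesssim K_f^{\,p+1}E(u)$.
Now let $j\to\infty$ and use lower semicontinuity.
\end{proof}

Call $u\in\cF$ \emph{flat} if, for all large $m$, it is constant on each terminal of level $m$.

\begin{lem}\label{lem:dense}
The flat functions are dense in $\cF$ for the seminorm $E^{1/p}$.
\end{lem}

\begin{proof}
By~\eqref{eq:monotone} we may use the equivalent seminorm $\|\phi\|=\limsup_mE_m(\phi)^{1/p}$.
Given $u\in\cF$, let $D_j$ be the convex hull of $\{u-h_iu:i\geq j\}$.
Each element of $D_j$ differs from $u$ by a flat function, and has $E_m=0$ for $m\leq j$.
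The infimum $\rho_j$ of $\|\cdot\|$ on $D_j$ increases to a limit $\rho$, which is finite by~\eqref{eq:interpolate}.
It suffices to show that $\rho=0$.

Suppose that $\rho>0$, and choose $\phi_j\in D_j$ with $\|\phi_j\|\to\rho$.
For large $j$ pick $i$ with $E_i(\phi_j)\geq\rho^p/2$, and then pick $k>\max(i,j)$.
We have $E_i(\phi_j-\phi_k)=E_i(\phi_j)$, so $E_m(\phi_j-\phi_k)\gtrsim\rho^p$ for all $m\geq i$.

Each $E_m^{1/p}$ is a linear map followed by an $\ell^p$-norm, and $\ell^p$ is uniformly convex because $p>1$.
So there is $\epsilon>0$, independent of $j$, with
\[
\rho_j\leq\big\|\tfrac12(\phi_j+\phi_k)\big\|\leq(1-\epsilon)\max(\|\phi_j\|,\|\phi_k\|).
\]
Letting $j\to\infty$ gives a contradiction.
\end{proof}

\section{The Distortion of Energy}\label{sec:distortion}

\subsection{Maps to the circle}
A continuous map to $\R/\Z$ is \emph{essential} if it has no continuous lift to $\R$.
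We define $O_m$ for maps $Z\to\R/\Z$ using diameters in $\R/\Z$.

\begin{lem}\label{lem:gap}
There is $\eta>0$, depending only on $L$, such that every essential map $\theta:Z\to\R/\Z$ has $O_m(\theta)\geq\eta$ for all large $m$.
\end{lem}

\begin{proof}
Take $m$ so large that $\theta$ has oscillation less than $1/4$ on each cell of level $m$.
Then $\theta$ lifts on each such cell, and every lift has the same oscillation as $\theta$, since cells are connected.
Suppose that $O_m(\theta)<\eta$.
Choose $\eta$ so small that Lemma~\ref{lem:poincare} gives the following, for any lift on any cell of level $j\leq m$: its terminal means differ by less than $1/(2M)$, and if $j<m$ then so do its means on the terminals of the children.

Let $u,u'$ be lifts on two cells of level $j\leq m$ that share a terminal $t$.
We claim that the integer-valued function $u-u'$ is constant on $t$.
For $j=m$ this follows from the oscillation bound.
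For $j<m$ it is constant on each subleg of $t$, by descending induction.
Its means on two sublegs differ by less than $1$, so the constants agree.

Now suppose that $\theta$ lifts on every cell of level $j\leq m$.
Consider the children of a cell of level $j-1$, or all the cells of level $0$ if $j=0$.
There are at most $M$ of them, and their adjacency graph is connected.
By the claim we can add integers to the lifts so that they agree on the terminals belonging to a spanning tree of this graph.
Then all the terminal means of all these lifts are within $1/2$ of each other.
By the claim again, the lifts agree on every shared terminal, so they glue.
By descending induction $\theta$ lifts on $Z$, a contradiction.
\end{proof}

The following proposition holds for all homeomorphisms, not only those in $G$.

\begin{prop}\label{prop:key}
Let $u\in C(Z)$ be constant on each terminal of level $k$, and let $f\in\Homeo(Z)$.
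Then $E_k(u)\lesssim E(u\circ f)$.
\end{prop}

\begin{proof}
Consider the cells $c$ of level $k$ with $r(c,u)>0$, and put $\ell_c=r(c,u)/(3q)$.
A cell has at most $q+1$ terminals.
So between the smallest and largest terminal values there is an open interval of length $3\ell_c$ containing no terminal value.
Let $I_c$ be its closed middle third.
Let $\chi_c:\R\to[0,1]$ be the continuous function that is $0$ below $I_c$, is $1$ above $I_c$, and is affine on $I_c$.

Take $\phi=h_j(u\circ f)$ with $j$ so large that $|\phi-u\circ f|<\min_c\ell_c$ everywhere.
On the preimage under $f$ of each terminal of $c$, the function $\chi_c\circ\phi$ is identically $0$ or identically $1$, and both cases occur.
We may therefore define a continuous map $\theta_c:Z\to\R/\Z$ by
\[
\theta_c=\chi_c\circ\phi\ \bmod 1\quad\text{on }f^{-1}(c),\qquad\theta_c=0\quad\text{elsewhere}.
\]

This map is essential.
To see this, let $c^*$ be the union of the other cells with the same base vertex as $c$.
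Both $c$ and $c^*$ are connected and contain all the terminals of $c$.
A lift of $\theta_c$ would be constant on $f^{-1}(c^*)$, and would differ from $\chi_c\circ\phi$ by a constant on $f^{-1}(c)$.
That is impossible.

The map $\theta_c$ vanishes outside the compact set $P_c=f^{-1}(c)\cap\phi^{-1}(I_c)$.
This set lies in the open set $f^{-1}(c-c^*)$, and these open sets are disjoint for different $c$.
For large $m$, a cell $B$ of level $m$ that meets $P_c$ is therefore contained in $f^{-1}(c-c^*)$.
On such a cell $\ell_c\osc_B(\theta_c)\leq\osc_B(\phi)$, while all the other maps $\theta_{c'}$ vanish.
By Lemma~\ref{lem:gap} and~\eqref{eq:interpolate}, for large $m$ we have
\[
E_k(u)\lesssim\eta\sum_c\ell_c^p\leq\sum_c\ell_c^p\,O_m(\theta_c)\leq O_m(\phi)\lesssim E(u\circ f).\qedhere
\]
\end{proof}

\begin{thm}\label{thm:energy}
There is $C_0$, depending only on $L$, such that $E(u\circ f)\leq C_0E(u)$ for all $f\in G$ and $u\in\cF$.
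\end{thm}

\begin{proof}
By Proposition~\ref{prop:key} and~\eqref{eq:monotone}, there is $C_0$ with $E(u)\leq C_0E(u\circ f^{-1})$ for all flat $u$ and all $f\in G$.
For fixed $f$, both sides are continuous on $\cF$ by Lemma~\ref{lem:bounded}.
So the inequality holds throughout $\cF$, by Lemma~\ref{lem:dense}.
Apply it to $u\circ f$, which lies in $\cF$ by Lemma~\ref{lem:bounded}.
\end{proof}

\subsection{Equicontinuity}

\begin{lem}\label{lem:points}
Let $V$ be a neighbourhood of $z\in Z$.
There are functions of arbitrarily small energy that equal $1$ near $z$ and vanish outside $V$.
\end{lem}

\begin{proof}
Assign the value $1$ to the terminals of the one or two cells of level $j$ containing $z$, and $0$ to the other terminals of level $j$.
Extend by Lemma~\ref{lem:extension}.
The result equals $1$ near $z$, has $O_m\lesssim1$ for $m\geq j$, and has small support if $j$ is large.

Choose $k$ such functions supported in $V$, each with support in the interior of the set where the previous one equals $1$.
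On a cell of sufficiently high level at most one of them is non-constant.
By~\eqref{eq:monotone} their average has energy $\lesssim k^{1-p}$.
\end{proof}

\begin{lem}\label{lem:paths}
For each $\epsilon>0$ there is $\kappa>0$ with the following property.
If $u\in\cF$ equals $0$ on one path and $1$ on another, both of diameter at least $\epsilon$, then $E(u)\geq\kappa$.
\end{lem}

\begin{proof}
Say that a path \emph{traverses} a cell if it has a subpath in the cell joining two different terminals.
Choose $j$ so that the cells of level $j$ have diameter less than $\epsilon/2$.
A path of diameter at least $\epsilon$ meets two terminals of level $j$, so it traverses a cell $c_0$ of level $j$.

Suppose that a path in a cell runs from the terminal $t$ to another terminal $t'$.
After its last visit to $t$ it traverses a child meeting $t$.
Likewise it traverses a child meeting $t'$, and these children are distinct by Lemma~\ref{lem:children}(\ref{it:two}).
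Fix $k$.
By repeatedly choosing the child with the smaller contribution to $E_{j+k}(u)$, we find traversed cells $c_0\supset c_1\supset\dots\supset c_k$ with
\[
E_{k-i}(u,c_i)\leq2^{-i}E(u).
\]
Summing the estimates of Lemma~\ref{lem:poincare}, the terminal means of $c_0$ and $c_k$ differ by $\lesssim E(u)^{1/p}$.
As $k\to\infty$, those of $c_k$ tend to the value of $u$ on the path.

So some terminal mean of level $j$ is within $\lesssim E(u)^{1/p}$ of $0$, and another is equally close to $1$.
Any two terminal means of level $j$ differ by at most $M^{j+1}E(u)^{1/p}$.
Hence $1\lesssim M^{j+1}E(u)^{1/p}$.
\end{proof}

By (B3) we can fix $\delta>0$ such that every triple of distinct points of $Z$ has a $\delta$-separated translate under $W$.
We also require that some triple be $2\delta$-separated.
Let $\cN$ be the set of $f\in G$ that send some $\delta$-separated triple to a $\delta$-separated triple.

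\begin{prop}\label{prop:compact}
The set $\cN$ is equicontinuous, and has compact closure in $\Homeo(Z)$.
\end{prop}

\begin{proof}
Let $z\in Z$ and $0<\epsilon\leq\delta$, and take $\kappa$ from Lemma~\ref{lem:paths}.
Choose an open side $V\ni z$ of diameter less than $\delta$.
Its complement is path connected, and contains two points of any $\delta$-separated triple.
By Lemma~\ref{lem:points} there is $u$ with $E(u)<\kappa/C_0$ that vanishes outside $V$ and equals $1$ on a path connected neighbourhood $V'$ of $z$.

For $f\in\cN$, the function $u\circ f^{-1}$ has energy less than $\kappa$ and vanishes on a path of diameter at least $\delta$.
It equals $1$ on $f(V')$, which therefore has diameter at most $\epsilon$.
This proves equicontinuity.
Since $\cN=\cN^{-1}$, the Arzel\`a--Ascoli theorem gives the rest.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Fix a $\delta$-separated triple $\tau$.
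For $f\in G$ and $x\in W$, choose $\Phi_f(x)\in W$ such that $\Phi_f(x)^{-1}fx\tau$ is $\delta$-separated.
Then $\Phi_f(x)^{-1}fx\in\cN$, so for each generator $v$ we have
\[
\Phi_f(x)^{-1}\Phi_f(xv)\in\cN v\,\cN,\qquad\Phi_{f^{-1}}(\Phi_f(x))^{-1}x\in\cN\cN.
\]
By Proposition~\ref{prop:compact} and (B3), only finitely many elements of $W$ act as members of these sets.
Hence $\Phi_f$ and $\Phi_{f^{-1}}$ are Lipschitz and coarsely inverse to each other, with constants independent of $f$.

The vertex $x$ is uniformly close to a centre of the ideal triangle $x\tau$, and $\Phi_f(x)$ is uniformly close to a centre of $fx\tau$.
Quasi-isometries coarsely preserve centres, so any quasi-isometry inducing $f$ is at finite distance from $\Phi_f$.
\end{proof}

\section{Recovering the Hyperplanes}\label{sec:walls}

\subsection{Walls have open stabilizers}

\begin{lem}\label{lem:open}
The group $G$ has an open subgroup $U$ whose closure $\overline U$ in $\Homeo(Z)$ is compact and has nowhere dense orbits.
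\end{lem}

\begin{proof}
Let $J$ be the union of the cells based at $1$ whose types lie on a fixed shortest cycle of $L$.
It is a proper closed subset of $Z$.
On one of its edge cells take a continuous function equal to $0$ and $1$ on the two terminals.
Reduce it modulo $1$ and extend by zero.
As in Proposition~\ref{prop:key}, the resulting map $\theta:Z\to\R/\Z$ is essential on $J$.

If $\theta\circ f$ is homotopic to $\theta$, then $f(J)$ meets $J$, since otherwise $\theta\circ f$ would vanish on $J$.
By (B3) there are $W$-translates $(J_i,\theta_i)$ of $(J,\theta)$, for $i=1,2,3$, such that the $J_i$ are as small as we like and more than $\delta$ apart.
Let $U$ be the group of $f\in G$ with $\theta_i\circ f$ homotopic to $\theta_i$ for each $i$.
It is open, because nearby maps to the circle are homotopic.
It lies in $\cN$, so $\overline U$ is compact.

By the equicontinuity of $\cN$, if $J_1$ is small enough then the $\overline U$-orbit of a point of $J_1$ stays close to $J_1$.
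So $\overline U$ is not transitive.
An orbit with interior would be open and closed in the connected space $Z$, so no orbit has interior.
\end{proof}

\begin{prop}\label{prop:stable}
Let $Y$ be a wall.
Some open subgroup of $G$ preserves each side of $Y$.
Consequently, if $f\in G$ is the identity on a neighbourhood of one point of $Y$, then $f$ preserves each side of $Y$.
\end{prop}

\begin{proof}
We may take $Y=\partial H(1,v)$.
If $\partial\h$ is small then $A_\h\subseteq U$.
By Lemma~\ref{lem:transitive}, every terminal of sufficiently high level therefore lies in a single $\overline U$-orbit.
The wall $Y$ is a finite union of such terminals.
So $Y^*=\overline UY$ is the union of the orbits of finitely many points $z_1,\dots,z_s$, and it is closed and nowhere dense.

We claim that $Z-Y^*$ has finitely many components.
The components are open, so each has an open stabilizer in $\overline U$, and hence a finite orbit.
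Each has a translate whose closure contains some $z_i$.
Consider finitely many components from different orbits, all with $z_i$ in their closures.
Let $V$ be the union of the one or two cells of level $m$ containing $z_i$.
For large $m$, each of our components meets the neighbourhood $V$ of $z_i$ without being contained in it.
So each meets the frontier of $V$.
This frontier lies in at most $2q+2$ terminals, and thus in at most $2q+2$ orbits.
Components meeting the same orbit are translates of each other.
Hence there are at most $s(2q+2)$ orbits of components, proving the claim.

An open subgroup of $U$ therefore preserves every component.
A closed side of $Y$ is the closure of the union of the components that it contains, so it is preserved too.

Now let $f$ be the identity near a point of $Y$.
By (B3) there is $\gamma\in W_{\lk(v)}$ of infinite order whose repelling point lies outside the support of $f$.
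The supports of $\gamma^kf\gamma^{-k}$ shrink to a point, so these elements converge to the identity and eventually preserve each side of $Y$.
Since $\gamma$ preserves each side, so does $f$.
\end{proof}

\subsection{Images of walls}
A \emph{$G$-wall} is the image $Y$ of a wall under an element of $G$.
By Lemma~\ref{lem:topology}, $Z-Y$ has two components $\Omega^+$ and $\Omega^-$, each with frontier $Y$.
Conjugating Proposition~\ref{prop:stable} gives the following, for every half-space $\h$:
\begin{equation}\label{eq:star}
\text{if }Y\not\subseteq\partial\h,\text{ then }A_\h\text{ preserves each of }\Omega^+,\ \Omega^-\text{ and }Y.
\end{equation}

Note also that a $G$-wall $Y$ contained in a wall $\partial H$ is equal to it.
Indeed, the open sides of $\partial H$ are connected and have dense union, so one lies in $\Omega^+$ and the other in $\Omega^-$.
Their common frontier then lies in $Y$.

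\begin{lem}\label{lem:tree}
The stabilizer in $G$ of a wall $\partial H$ acts on it by automorphisms of the tree $H$.
\end{lem}

\begin{proof}
The tree is determined by its legs, ordered by inclusion.
So it suffices to show that $f(t)$ is a leg whenever $f\in G$ preserves $\partial H$ and $t$ is a leg of $H$.
Say that two subsets of $\partial H$ \emph{cross} if they divide it into four non-empty parts.

First we show that $f(t)$ crosses no leg.
The leg $t$ and its complement lie in the two open sides of a wall $\partial H'$.
Put $Y=f(\partial H')$, so that $f(t)\subseteq\Omega^+$ and $\partial H-f(t)\subseteq\Omega^-$, say.
Let $H''$ be any hyperplane crossing $H$.
If $Y=\partial H''$, then $f(t)$ is one of the two legs cut out by $H''$.
Otherwise~\eqref{eq:star} applies to one of the half-spaces of $H''$.
By Lemma~\ref{lem:transitive}, the leg of $H$ in that half-space lies in $f(t)$ or in its complement.
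In either case $f(t)$ does not cross the legs cut out by $H''$.

Call a leg \emph{mixed} if it meets both $f(t)$ and its complement.
Starting at any vertex of $H$, step in the direction of a mixed leg for as long as possible.
We never backtrack, because the complement of a mixed leg is not mixed.
We eventually stop, because $f(t)$ is open and closed in $\partial H$.
So $f(t)$ is the union of $j$ of the $q+1$ legs at some vertex, where $1\leq j\leq q$.

If $2\leq j\leq q-1$, then $f(t)$ crosses $\pi f(t)$, where $\pi\in\Aut(X)$ preserves $H$ and induces a suitable transposition of these legs.
Then $t$ crosses $f^{-1}\pi f(t)$, contradicting the first step applied to $f^{-1}\pi f$.
So $j=1$ or $j=q$, and $f(t)$ is a leg.
\end{proof}

\subsection{The odd graphs}

\begin{prop}\label{prop:odd}
Let $L=\frakK_n(\Delta)$ with $n\geq2$ and $|\Delta|=2n+1$.
Then every $G$-wall is a wall.
\end{prop}

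\begin{proof}
Suppose that $Y$ is a $G$-wall that is not a wall.
Then it is contained in no wall.
Say that a hyperplane \emph{cuts} $Y$ if $Y$ meets both of its open sides.
Call a vertex $x$ \emph{central} if $Y\not\subseteq Z^+(x,v)$ for all $v$.

Central vertices exist.
To find one, start anywhere and move from $x$ to $xv$ whenever $Y\subseteq Z^+(x,v)$.
No hyperplane is crossed twice, since $Y$ lies in no wall.
By (B1) the process stops, because $Y$ has positive diameter.

For central $x$, let $S_x$ be the set of $v$ such that $H(x,v)$ cuts $Y$.
If $v\in S_x$, then $xv$ is central.
Indeed $Y\not\subseteq Z^+(xv,v)$, and each other $Z^+(xv,a)$ lies in $Z^+(x,a)$ or in $Z^+(x,v)$.

If $a\notin S_x$, then the connected set $Z^\circ(x,a)$ misses $Y$, so it lies in $\Omega^+$ or in $\Omega^-$.
This gives $a$ a \emph{sign} at $x$.
Adjacent vertices of $L-S_x$ have the same sign, since their open sides meet.
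By~\eqref{eq:half} and~\eqref{eq:star}, if $v\in S_x$ then $x\Sym(v)x^{-1}$ preserves $\Omega^+$, $\Omega^-$ and $Y$.
In particular $\Sym(v)$ preserves $S_x$ and the signs at $x$.

\medskip
\emph{Step 1: $S_x$ contains no star.}
Suppose that $\st(v)\subseteq S_x$.
By~\eqref{eq:star} and Lemma~\ref{lem:transitive}, each leg $t(x,v,w)$ lies in one of $\Omega^+$, $\Omega^-$ and $Y$.
The groups $x\Sym(w)x^{-1}$ with $w\in\lk(v)$ together permute these legs transitively.
So $\partial H(x,v)$ lies in just one of the three sets, and it misses $\Omega^+$, say.
Being connected, $\Omega^+$ lies on one side of this wall.
Its closure contains $Y$, so $H(x,v)$ does not cut $Y$, a contradiction.

\medskip
\emph{Step 2: both signs occur at some central vertex.}
Let $x_0$ be central, let $z\in\Omega^+$, and follow a combinatorial geodesic ray from $x_0$ to $z$.
The boundaries of the half-spaces that it enters contain $z$, and their diameters tend to $0$.
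So the ray eventually crosses a hyperplane that does not cut $Y$.
Suppose that this first happens on the edge from $x$ to $xa$.
Then $x$ is central and $z$ lies in the closure of $Z^\circ(x,a)$, so $a$ has sign $+$ at $x$.

Treating $\Omega^-$ in the same way, we get a path of central vertices, crossing only hyperplanes that cut $Y$, from a vertex where $+$ occurs to a vertex where $-$ occurs.
For an edge of this path from $y$ to $yv$, Step~1 provides $a\in\lk(v)-S_y$.
Since $\h(y,a)=\h(yv,a)$, consecutive vertices have a sign in common.
So both signs occur at some vertex of the path.

\medskip
\emph{Step 3: if both signs occur at $x$, then $S_x=\lk(w)$ for some $w$, and $w$ is the only vertex with its sign.}
The groups $\Sym(v)$ with $v\in S_x$ generate a product of symmetric groups on disjoint blocks of size at least $n$.
Since $S_x$ is invariant, it consists of all the $n$-element subsets of these blocks.
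As $|\Delta|=2n+1$, the possibilities are as follows.
\begin{itemize}
\item There are at most two blocks, all of size $n$. Then $|S_x|\leq2$, so $L-S_x$ is connected and only one sign occurs.
\item There are two blocks, of sizes $n$ and $n+1$. Then $S_x$ is a star, contrary to Step~1.
\item There is one block $\Sigma$, with $|\Sigma|\geq\max(n+2,5)$. By Lemma~\ref{lem:tree}, the action of $x\Alt(\Sigma)x^{-1}$ on $Y$ comes from an action on an $(n+1)$-regular tree. This finite simple group fixes a vertex of the tree. Its order exceeds $(n+1)!$, so it fixes all neighbours of any fixed vertex, and therefore acts trivially. But it sends $Y\cap Z^\circ(x,v)$ to $Y\cap Z^\circ(x,v')$ for some distinct non-adjacent $v,v'\in S_x$. These sets are disjoint and non-empty, a contradiction.
\item There is one block $\Sigma$, with $n=2$ and $|\Sigma|=4$. Then $\Sym(\Sigma)$ is transitive on the vertices outside $S_x$, so only one sign occurs.
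\item There is one block $\Sigma$, of size $n+1$. Then $S_x=\lk(w)$ for $w=\Delta-\Sigma$.
\end{itemize}
Only the last case remains.
There all vertices of the connected graph $L-\st(w)$ have the same sign, and $w$ must have the other.

\medskip
\emph{Step 4: conclusion.}
By Steps 2 and 3 there is a central vertex $x$ with $S_x=\lk(w)$, at which $w$ has sign $-$, say, and all of $L-\st(w)$ has sign $+$.
Let $v\in\lk(w)$.
The vertices of $\lk(v)$ have the same signs at $xv$ as at $x$: the vertex $w$ has sign $-$, and the other $n\geq2$ have sign $+$.
Step~3 then forces the configuration at $xv$ to be the same as that at $x$.

By induction this configuration occurs at every $y\in xW_{\lk(w)}$.
So $Z^+(y,a)$ lies in the closure of $\Omega^+$ for all such $y$ and all $a\notin\st(w)$.
By~\eqref{eq:side} we get
\[
Z^\circ(x,w)\subseteq\Omega^-\subseteq Z^+(x,w).
\]
As $\Omega^-$ is open, it equals $Z^\circ(x,w)$.
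Taking frontiers gives $Y=\partial H(x,w)$, contrary to our supposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f\in G$ be induced by the given quasi-isometry.
By Proposition~\ref{prop:odd}, $f$ permutes the walls, and hence their closed sides.
By Lemma~\ref{lem:topology}(\ref{it:order}) it induces a permutation of the half-spaces of $X$ that preserves inclusion and opposition.
A finite dimensional CAT(0) cube complex is canonically recovered from its half-spaces with this structure~\cite{Sageev14}.
So the permutation is induced by a unique $g\in\Aut(X)$.

The homeomorphism $g^{-1}f$ preserves every open side, so it is the identity by Lemma~\ref{lem:topology}(\ref{it:small}).
By (B2) the quasi-isometry is at finite distance from $g$.
Any automorphism with this property induces $f$, and hence the same permutation of half-spaces, so it equals $g$.
\end{proof}

\section{The Non-hyperbolic Kneser Complexes}\label{sec:exotic}

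It remains to construct the lattices used in Corollary~\ref{cor:rigid}.
Radu found a subgroup of $\Aut(T_3)\times\Aut(T_3)$, where $T_3$ is the $3$-regular tree, that is simply transitive on the vertices of $T_3\times T_3$ and is not residually finite~\cite[Proposition 5.4]{Radu20}.
We extend it to $D(L)$ along a retraction.
Huang obtained a similar result for right angled Artin groups~\cite[Theorem 1.8]{Huang18}.

\begin{prop}\label{prop:exotic}
Let $L=\frakK_n(\Delta)$ with $n\geq2$ and $|\Delta|\geq2n+2$.
Some subgroup of $\Aut(D(L))$ is simply transitive on vertices and is not residually finite.
In particular it is not virtually special.
\end{prop}

\begin{proof}
Choose disjoint sets $\Sigma_1,\Sigma_2\subseteq\Delta$ of size $n+1$, and subsets $P_i\subseteq\Sigma_i$ of size $3$.
The six vertices $\Sigma_i-\{j\}$ with $j\in P_i$ span a copy of $K_{3,3}$.
They generate a subgroup $W_0\leqslant W_L$ with Davis complex $T_3\times T_3$.
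Let $r:W_L\to W_0$ be the retraction killing the other generators, and let $\Lambda$ be Radu's group.

For $g\in\Lambda$ and $y\in W_0$, there is a unique $\pi(g,y)\in\Sym(P_1)\times\Sym(P_2)$ with $g(yv)=g(y)\cdot\pi(g,y)(v)$ for each of the six generators $v$.
If $v=\Sigma_1-\{j\}$, then $\pi(g,y)$ and $\pi(g,yv)$ agree on $P_2$ and at $j$.
So they agree on $\Delta-v$, and hence on the star of $v$ in $L$.
The same holds for $v\subseteq\Sigma_2$.
It follows that $\pi(g,r(x))$ and $\pi(g,r(xv))$ agree on $\st(v)$, for all $x\in W_L$ and all vertices $v$ of $L$.
Therefore the rule
\[
\hat g(1)=g(1),\qquad\hat g(xv)=\hat g(x)\cdot\pi(g,r(x))(v)
\]
respects the relations of $W_L$.
It defines a cubical map of $D(L)$ that is an isomorphism on each link, and so is an automorphism.

We have $\hat g|_{W_0}=g$ and $r\hat g=gr$, so $g\mapsto\hat g$ is an injective homomorphism.
For $\nu\in\ker r$, the automorphism $\hat g\nu\hat g^{-1}$ preserves edge labels and each fibre of $r$, so it lies in $\ker r$.
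Now $\ker r$ is simply transitive on each fibre, and $\Lambda$ is simply transitive on the set of fibres.
Hence $\ker r\rtimes\Lambda$ is simply transitive on the vertices of $D(L)$.
It contains $\Lambda$, so it is not residually finite.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol13}
I.~Agol.
\newblock The virtual {H}aken conjecture.
\newblock {\em Doc. Math.}, 18:1045--1087, 2013.
\newblock With an appendix by I.~Agol, D.~Groves and J.~Manning.

\bibitem{BKM09}
M.~Bonk, B.~Kleiner and S.~Merenkov.
\newblock Rigidity of {S}chottky sets.
\newblock {\em Amer. J. Math.}, 131:409--443, 2009.

\bibitem{BoundsXie20}
J.~Bounds and X.~Xie.
\newblock Quasi-isometric rigidity of a class of right-angled {C}oxeter groups.
\newblock {\em Proc. Amer. Math. Soc.}, 148, 2020. arXiv:1804.03123.

\bibitem{BourdonKleiner13}
M.~Bourdon and B.~Kleiner.
\newblock Combinatorial modulus, the combinatorial {L}oewner property, and {C}oxeter groups.
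\newblock {\em Groups Geom. Dyn.}, 7:39--107, 2013.

\bibitem{BourdonPajot00}
M.~Bourdon and H.~Pajot.
\newblock Rigidity of quasi-isometries for some hyperbolic buildings.
\newblock {\em Comment. Math. Helv.}, 75:701--736, 2000.

\bibitem{BridsonHaefliger99}
M.~R. Bridson and A.~Haefliger.
\newblock {\em Metric spaces of non-positive curvature}.
\newblock Springer, 1999.

\bibitem{CaoGuQiu22}
S.~Cao, Q.~Gu and H.~Qiu.
\newblock $p$-energies on p.c.f. self-similar sets.
\newblock {\em Adv. Math.}, 405, 2022.

\bibitem{Davis08}
M.~W. Davis.
\newblock {\em The geometry and topology of {C}oxeter groups}.
\newblock Princeton University Press, 2008.

\bibitem{Ferrand96}
J.~Ferrand.
\newblock The action of conformal transformations on a {R}iemannian manifold.
\newblock {\em Math. Ann.}, 304:277--291, 1996.

\bibitem{GodsilRoyle}
C.~Godsil and G.~Royle.
\newblock {\em Algebraic graph theory}.
\newblock Springer, 2001.

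\bibitem{Haglund06}
F.~Haglund.
\newblock Commensurability and separability of quasiconvex subgroups.
\newblock {\em Algebr. Geom. Topol.}, 6:949--1024, 2006.

\bibitem{HaglundPaulin98}
F.~Haglund and F.~Paulin.
\newblock Simplicit\'e de groupes d'automorphismes d'espaces \`a courbure n\'egative.
\newblock {\em Geom. Topol. Monogr.}, 1:181--248, 1998.

\bibitem{Huang18}
J.~Huang.
\newblock Commensurability of groups quasi-isometric to {RAAG}s.
\newblock {\em Invent. Math.}, 213:1179--1247, 2018.

\bibitem{KapovichKleiner00}
M.~Kapovich and B.~Kleiner.
\newblock Hyperbolic groups with low-dimensional boundary.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup.}, 33:647--669, 2000.

\bibitem{Kigami23}
J.~Kigami.
\newblock {\em Conductive homogeneity of compact metric spaces and construction of $p$-energy}.
\newblock Memoirs of the European Mathematical Society, 2023.

\bibitem{Lazarovich18}
N.~Lazarovich.
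\newblock On regular {CAT(0)} cube complexes and the simplicity of automorphism groups of rank-one {CAT(0)} cube complexes.
\newblock {\em Comment. Math. Helv.}, 93:33--54, 2018.

\bibitem{Leighton82}
F.~T. Leighton.
\newblock Finite common coverings of graphs.
\newblock {\em J. Combin. Theory Ser. B}, 33:231--238, 1982.

\bibitem{Moussong88}
G.~Moussong.
\newblock {\em Hyperbolic {C}oxeter groups}.
\newblock PhD thesis, The Ohio State University, 1988.

\bibitem{NibloReeves98}
G.~A. Niblo and L.~D. Reeves.
\newblock The geometry of cube complexes and the complexity of their fundamental groups.
\newblock {\em Topology}, 37:621--633, 1998.

\bibitem{Pansu89}
P.~Pansu.
\newblock M\'etriques de {C}arnot--{C}arath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un.
\newblock {\em Ann. of Math.}, 129:1--60, 1989.

\bibitem{Radu20}
N.~Radu.
\newblock New simple lattices in products of trees and their projections.
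\newblock {\em Canad. J. Math.}, 72, 2020.
\newblock With an appendix by P.-E. Caprace. Numbering as in arXiv:1712.01091.

\bibitem{Sageev14}
M.~Sageev.
\newblock {CAT(0)} cube complexes and groups.
\newblock In {\em Geometric group theory}, IAS/Park City Math. Ser. 21, pages 7--54. Amer. Math. Soc., 2014.

\bibitem{Shepherd24}
S.~Shepherd.
\newblock Commensurability of lattices in right-angled buildings.
\newblock {\em Adv. Math.}, 441, 2024. arXiv:2203.01210.

\bibitem{ShepherdWoodhouse22}
S.~Shepherd and D.~J. Woodhouse.
\newblock Quasi-isometric rigidity for graphs of virtually free groups with two-ended edge groups.
\newblock {\em J. Reine Angew. Math.}, 782, 2022. arXiv:2007.10034.

\bibitem{White86}
B.~White.
\newblock Infima of energy functionals in homotopy classes of mappings.
\newblock {\em J. Differential Geom.}, 23:127--142, 1986.

\bibitem{Woodhouse23}
D.~J. Woodhouse.
\newblock Leighton's theorem and regular cube complexes.
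\newblock {\em Algebr. Geom. Topol.}, 23(7), 2023. arXiv:2109.03295.

\bibitem{Xie06}
X.~Xie.
\newblock Quasi-isometric rigidity of {F}uchsian buildings.
\newblock {\em Topology}, 45:101--169, 2006.

\end{thebibliography}

\end{document}
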